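\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Ind{\operatorname{Ind}}
\def\sgn{\operatorname{sgn}}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\varepsilon}
\def\s{\sigma}
\def\vp{\varphi}

\begin{document}
\title{Commuting algebras and components of unitarily induced representations of $GSpin$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the representation of a $p$--adic group $GSpin(V)$ induced from an arbitrary irreducible unitary representation of a Levi subgroup. Its components are indexed by the integer points of a polytope cut out of a box by inequalities $\pm j_x\pm j_y\leq d$, taken modulo an involution in some even dimensional cases. Up to this involution, the commuting algebra has generators coming from corank one and relations coming from corank two. For discrete series the polytope is a cube, which recovers the $R$--groups of Ban and Goldberg.
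\end{abstract}
\maketitle

\section*{Introduction}
This paper concerns unitary parabolic induction for general spin groups. Let $F$ be a $p$--adic field, $V$ a nondegenerate quadratic space over $F$, and $G=GSpin(V)$. A Levi subgroup of $G$ and an irreducible representation of it have the form
$$M\simeq GL_{n_1}(F)\times\cdots\times GL_{n_r}(F)\times GSpin(V_0),\qquad \s\simeq\s_1\otimes\cdots\otimes\s_r\otimes\tau.$$
If $\s$ is unitary, then the induced representation $i_{G,M}(\s)$ is semisimple, and its decomposition is governed by its commuting algebra $\mathcal C(\s)$.

For $\s$ in the discrete series, $\mathcal C(\s)$ is a twisted group algebra of the Knapp--Stein $R$--group \cite{Si}. Extending the work of Goldberg \cite{Go} on classical groups, Ban and Goldberg \cite{BG} proved for split $G$ that this group is $\Z_2^d$ and that the twisting is trivial. For $\dim V$ odd, $d$ counts the inequivalent $\s_i$ for which the corank one representation $\s_i\rtimes\tau$ reduces. A component of $i_{G,M}(\s)$ is thus obtained by choosing, independently, a component of each of these. The components are the vertices of a cube.

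We extend this description to all unitary $\s$ and all $V$. The theory of $R$--groups no longer applies, and the number of components need not be a power of two (Remark \ref{example}). The product $\s_1\times\cdots\times\s_r$ factors into Speh representations and their complementary series, each with two integer parameters $a,b$. Let $J$ be the set of self-dual factors, and suppose first that $\dim V$ is odd. We show that for $x\in J$ the components of $x\rtimes\tau$ form a chain $\pi_{x,0},\dots,\pi_{x,n_x}$, with $n_x\leq\min(a,b)$. Our main result is that the components of $i_{G,M}(\s)$ are inequivalent and correspond exactly to the integer solutions of a system
$$0\leq j_x\leq n_x,\qquad \pm j_x\pm j_y\leq d_{xy}^{\pm\pm}\qquad (x,y\in J),$$
in which $d_{xy}^{\pm\pm}$ is determined by the corank two representation $x\times y\rtimes\tau$. This gives a presentation of $\mathcal C(\s)$ (cf.\ Theorems \ref{main} and \ref{odd}). All the inequalities are consequences of interlacing conditions between neighbors in an explicit square lattice. For $\dim V$ even one sometimes has to divide by an involution (Theorem \ref{even}). As a special case, the description of $\mathcal C(\s)$ in \cite{BG} holds for every unitary $\tau$, provided the $\s_i$ are discrete series (Corollary \ref{Rgroup}).

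The closest earlier results concern symplectic and orthogonal groups, with $\s$ of Arthur type. There multiplicity one is due to M{\oe}glin \cite{Mo}, and the components can be found from the work of Xu \cite{Xu} and Atobe \cite{At1,At2}; see also Bo\v snjak and Stadler \cite{BS}. Their nonvanishing conditions suggested the shape of our inequalities. For $Sp_{2n}$ and split $SO_{2n+1}$, Atobe and M\'inguez \cite{AM} proved that the good parity part of a unitary representation is of Arthur type, and Lo \cite{Lo} has studied the case of bad parity. We use neither Arthur's classification nor any description of $\tau$.

Our method starts from an argument of Kang, Kashiwara, Kim and Oh \cite{KKKO}, brought to $p$--adic groups by Lapid and M\'inguez \cite{LM}. That argument uses the leading term of an intertwining operator, and we also use the next term. The combinatorics is that of height functions, as in \cite{Pr}. Just as \cite{BG} takes reducibility in corank one as given, we take the integers $n_x$ and $d_{xy}^{\pm\pm}$ as given, and do not compute them from a parameter of $\tau$. We do not extend the results of \cite{BG} on elliptic representations or Arthur $R$--groups.

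Section 1 fixes notation and lists the results we quote. Section 2 compares subrepresentations of different induced representations, and Section 3 applies this in corank one. In Section 4 we determine the set of components for $GPin(V)$. Section 5 returns to $GSpin(V)$.

\section{Preliminaries}
Let $G^+(V)=GPin(V)$ be the group of homogeneous units of the Clifford algebra which normalize $V$. The kernel of its parity character $\sgn$ is $GSpin(V)$. For $V=0$ both groups are $F^\times$. Representations are smooth and of finite length. We fix a unitary character $\omega$ of $F^\times$. The central subgroup $F^\times$ of $G^+(V)$ acts by $\omega$ on our representations, and by $\omega^{-1}$ on their contragredients.

Suppose $V=X\oplus V_0\oplus X^*$, with $X,X^*$ isotropic with dual bases $e_i,e_i^*$, $1\leq i\leq k$. The stabilizer of $X$ has Levi factor $GL_k(F)\times G^+(V_0)$. We write $\s\rtimes N$ for normalized induction from it, and $\s\times\s'$ for induction in general linear groups. We put $\deg\s=k$ and $\nu=|\det|$. The element $w=\prod(e_i+e_i^*)$ conjugates $(g,h)$ to $({}^tg^{-1},\det(g)\sgn(h)^kh)$. Put $\s^\vee(g)=\omega(\det g)\s({}^tg^{-1})$, so that $\s^\vee\simeq\tilde\s\otimes\omega$ for irreducible $\s$. We use $w$ only when $\omega(-1)^k=1$, and then it takes $\s\otimes N$ to $\s^\vee\otimes N$. This condition holds if $\s$ is irreducible and {\bf self-dual}, meaning $\s^\vee\simeq\s$.

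\subsection{General linear groups}
If $\b\otimes\a$ is an irreducible subquotient of a Jacquet module of $\s$, we call $\b$ a {\bf left part} and $\a$ a {\bf right part} of $\s$. The trivial representation $1$ of $GL_0$ is both. Taking contragredients interchanges left and right parts.

Fix a supercuspidal $\rho$, and put $\rho\nu^{i-j}$ in the box $(i,j)\in\Z^2$. We call $\rho\nu^\Z$ a {\bf line}. The rows of a skew diagram are segments, so the diagram defines an irreducible representation by the Langlands classification. A rectangle $p=[i_1,i_2]\times[j_1,j_2]$ with $a$ columns and $b$ rows defines the essentially Speh representation
$$u(\rho,a,b)\nu^{e},\qquad e=(i_1+i_2-j_1-j_2)/2,$$
which we also denote by $p$. It is $1$ if $ab=0$. The translate $p[m]=p+(m,m)$ defines the same representation. We write $q\leq p$ if each of the four coordinates of $q$ is at most that of $p$. We quote three results.

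\begin{enumerate}[(G1)]
\item (\cite{KL}) A maximal Jacquet module of $p$ is the direct sum of the $\b\otimes(p\setminus\b)$, over the Young diagrams $\b\subset p$ of the appropriate size with corner $(i_1,j_1)$.
\item (\cite{Be,Ta1}) A product of irreducible unitary representations is irreducible. Each irreducible unitary representation is a product of {\bf basic} ones,
$$u(\rho,a,b),\qquad u(\rho,a,b;t)=u(\rho,a,b)\nu^t\times u(\rho,a,b)\nu^{-t},$$
with $\rho$ unitary and $0<t<1/2$. We call $u(\rho,a,b)\nu^{\pm t}$ the {\bf halves} of $u(\rho,a,b;t)$.
\item (\cite{Ta2}) $u(\rho,a,b)\nu^{1/2}\times u(\rho,a,b)\nu^{-1/2}$ has the two composition factors $u(\rho,a+1,b)\times u(\rho,a-1,b)$ and $u(\rho,a,b+1)\times u(\rho,a,b-1)$.
\end{enumerate}

Suppose $\a\neq1$ is a right part of a rectangle $q$ and a left part of a rectangle $p$. By (G1) its row lengths are both nondecreasing and nonincreasing. So $\a$ is a rectangle with two prescribed corner entries, and it is determined by its degree. After replacing $q$ by some $q[m]$, we have $q\leq p$ and $\a=p\cap q$.

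A subproduct of an irreducible product is irreducible, and we apply (G2) in this form without comment. For example, $u\nu^{\pm1/2}\times u'$ is irreducible for unitary Speh representations $u,u'$, as one sees by twisting by $\nu^{\mp1/4}$. When $\s\times\s'$ is irreducible we identify it with $\s'\times\s$, and denote the isomorphism by $A$.

\subsection{Intertwining operators}
Let $J(s,\s,N):\s\nu^s\rtimes N\to\s^\vee\nu^{-s}\rtimes N$ be the standard operator attached to $w$. Let $J(\s\nu^s,\s')$ be the standard operator interchanging two general linear factors. The defining integrals take place in the connected group, so \cite[IV]{Wa} applies. The operators are rational, functorial, and bijective for generic $s$. Up to nonzero constants independent of $N$,
\begin{align}
J(s,\s,\s'\rtimes N)&=J(\s',\s^\vee\nu^{-s})\,(1\times J(s,\s,N))\,J(\s\nu^s,\s'),\label{J1}\\
J(s,\s\times\s',N)&=(1\times J(s,\s,N))\,J(\s\nu^s,\s'^\vee\nu^{-s})\,(1\times J(s,\s',N)).\label{J2}
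\end{align}
The {\bf order} and {\bf leading coefficient} of an operator refer to its Laurent expansion at $s=0$. The leading coefficient is an intertwining map. It is invertible once it is injective or surjective, since its source and target have spaces of fixed vectors of the same dimensions.

\section{Subrepresentations of induced representations}
Let $p$ be essentially Speh. If $\a$ is a right part of $p$, there is an embedding $p\hookrightarrow\b\times\a$, unique up to scalars. For a subrepresentation $S\subset p\rtimes N$, let $D_\a(S)$ be the smallest $Z\subset\a\rtimes N$ with $S\subset\b\rtimes Z$. Thus evaluation at $1$ maps $S$ onto $\b\otimes D_\a(S)$. If $\a$ is a left part, there is a surjection $\g\times\a\to p$. For $Z\subset\a\rtimes N$, let $U_\a(Z)$ be the image of $\g\rtimes Z$ in $p\rtimes N$. For $\a=1$ these definitions make sense for any irreducible $p$. Writing $Y^\perp\subset\tilde p\rtimes\tilde N$ for the annihilator of $Y\subset p\rtimes N$, we have
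\begin{equation}\label{dual}
U_\a(Z)\subset Y\iff Z\perp D_{\tilde\a}(Y^\perp).
\end{equation}
The operation $D_\a$ takes nonzero subrepresentations to nonzero ones, and the whole space to the whole space. By (G1) it is transitive in $\a$. By \eqref{dual}, $U_\a$ has the same three properties.

Let $\pi_1,\dots,\pi_4$ be irreducible, of degrees $k_1+k_2=k_3+k_4=n$. Elements of $\pi_1\times\pi_2$ and $\pi_1\rtimes S$ are sections over a variety of $k_1$--dimensional subspaces $X'$. Let $X$ be the standard subspace of dimension $k_3$. The subscript $\leq i$ indicates the sections supported where $\dim(X\cap X')\leq i$. A {\bf map of level $i$} is a nonzero map
$$\ell:(\pi_1\times\pi_2)_{\leq i}\to\pi_3\otimes\pi_4$$
which vanishes on $(\pi_1\times\pi_2)_{\leq i-1}$ and has the same equivariance, under the stabilizer of $X$, as evaluation at $1$ on $\pi_3\times\pi_4$. Applied pointwise, it gives
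$$\ell_N:(\pi_1\times\pi_2\rtimes N)_{\leq i}\to\pi_3\otimes(\pi_4\rtimes N).$$
A nonzero intertwining map $\pi_1\times\pi_2\to\pi_3\times\pi_4$, followed by evaluation, restricts to a map of level $i$ for exactly one $i$.

\begin{lemma}\label{support}
Let $\ell$ have level $i$, and put $j=k_2-k_3+i$.
\begin{enumerate}[(a)]
\item Some left part of $\pi_1$ of degree $i$ is a right part of $\pi_3$. Some right part $\a$ of $\pi_2$ of degree $j$ is a left part of $\pi_4$. If $i=0$, then $\pi_3$ is a left part of $\pi_2$.
\item Suppose $j=0$, or $\pi_2$ and $\pi_4$ are essentially Speh. For $S\subset\pi_2\rtimes N$ and $Y\subset\pi_4\rtimes N$,
$$\ell_N\big((\pi_1\rtimes S)_{\leq i}\big)\subset\pi_3\otimes Y\iff U_\a D_\a(S)\subset Y.$$
\item Suppose further that $\ell$ comes from an intertwining map $e$, and that no left part of $\pi_1$ of degree $>i$ is a right part of $\pi_3$. Then the conditions in (b) are equivalent to $e(\pi_1\rtimes S)\subset\pi_3\rtimes Y$.
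\end{enumerate}
\end{lemma}

\begin{proof}
Write $F^n=X_0\oplus X_1\oplus X_2\oplus X_3$, with $X=X_0\oplus X_2$, $\dim X_0=i$ and $\dim X_3=j$. Take $X'=X_0\oplus X_1$ as base point. Let $P\supset H$ be the stabilizers in $GL_n(F)$ of $X$ and of $(X,X')$. The map $\ell$ factors through restriction to the $P$--orbit of $X'$. By Frobenius reciprocity,
$$\langle\ell(\vp),y\rangle=\int_{H\backslash P}B(\vp(g),g\cdot y),\qquad y\in\tilde\pi_3\otimes\tilde\pi_4,$$
for a nonzero form $B$ on $\pi_1\otimes\pi_2\otimes\tilde\pi_3\otimes\tilde\pi_4$ making the integrand a density. The subgroups of $H$ given by $\operatorname{Hom}(X_1,X_0)$, $\operatorname{Hom}(X_3,X_2)$, $\operatorname{Hom}(X_2,X_0)$ and $\operatorname{Hom}(X_3,X_1)$ each act on only one of the four factors. So $B$ factors through the four corresponding normalized Jacquet modules, where it is invariant under $\prod GL(X_h)$, as in the geometric lemma \cite{BZ}. Considering $X_0$, $X_3$ and $X_2$ in turn gives (a).

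In (b), $\a$ is unique. By (G1), $B$ factors through the summands $\b\otimes\a$ and $\tilde\g\otimes\tilde\a$ of the Jacquet modules of $\pi_2$ and $\tilde\pi_4$. It is the pairing of $\a$ with $\tilde\a$, tensored with a nonzero form $B_0$ in the other variables.

Let $\mathbf P\supset\mathbf H\supset\mathbf H_1$ be the stabilizers in $G^+$ of $X$, $(X,X')$ and $(X,X',F^n)$. By Witt's theorem, $\mathbf H\backslash\mathbf P$ is the set $O_i$ of isotropic $k_1$--dimensional subspaces of $X^\perp$ meeting $X$ in dimension $i$. It is closed in the open set where this dimension is at most $i$. So the restrictions to $O_i$ of the $f\in(\pi_1\rtimes S)_{\leq i}$ are all the compactly supported sections. For $y\in\tilde\pi_3\otimes Y^\perp$, the number $\langle\ell_N(f),y\rangle$ is the integral over $\mathbf H_1\backslash\mathbf P$ of a compactly supported density. We integrate first over $\mathbf H_1\backslash\mathbf H$, which is the flag variety carrying $\a\rtimes N$. This gives
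$$\langle\ell_N(f),y\rangle=\int_{O_i}B_1(f(g),g\cdot y).$$
Here $B_1$ is $B_0$ tensored with the pairing of $\a\rtimes N$ with $\tilde\a\rtimes\tilde N$, and $S$ and $Y^\perp$ enter through their images $\b\otimes D_\a(S)$ and $\tilde\g\otimes D_{\tilde\a}(Y^\perp)$. Taking $f$ with small support, we see that all these integrals vanish if and only if $D_\a(S)\perp D_{\tilde\a}(Y^\perp)$. Now apply \eqref{dual}.

For (c), let $\theta:\pi_1\rtimes S\to\pi_3\otimes\big((\pi_4\rtimes N)/Y\big)$ be $e$ followed by evaluation. It factors through restriction to $\bigcup O_{i'}$. Suppose $\theta\neq0$, and let $i'$ be minimal with $\theta\neq0$ on $(\pi_1\rtimes S)_{\leq i'}$. The geometric lemma for $O_{i'}$ gives a nonzero map $\lambda\times\lambda'\to\pi_3$, with $\lambda$ a left part of $\pi_1$ of degree $i'$. Then $\lambda$ is a right part of $\pi_3$. So $i'\leq i$, and the conditions in (b) fail. The converse is clear.
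\end{proof}

\begin{corollary}\label{swap}
Let $p,q$ be irreducible, and let $A:p\times q\to q\times p$ be nonzero. Suppose $S\subset q\rtimes N$ and $Y\subset p\rtimes N$ satisfy $A(p\rtimes S)\subset q\rtimes Y$.
\begin{enumerate}[(a)]
\item If no nontrivial left part of $p$ is a right part of $q$, then $p\rtimes D_1(S)\subset Y$.
\item If $p,q$ are essentially Speh, then $U_\a D_\a(S)\subset Y$ for some right part $\a$ of $q$ which is a left part of $p$.
\end{enumerate}
\end{corollary}

For rectangles $q\leq p$, put $\Phi_{p,q}=U_{p\cap q}D_{p\cap q}$. It takes subrepresentations of $q\rtimes N$ to subrepresentations of $p\rtimes N$.

\begin{lemma}\label{compose}
If $q\leq z\leq p$, then $\Phi_{p,z}\Phi_{z,q}=\Phi_{p,q}$. Also $D_1\Phi_{p,q}=D_1$.
\end{lemma}

\begin{proof}
By transitivity it suffices to show that $D_\mu U_\lambda=U_{\lambda\cap\mu}D_{\lambda\cap\mu}$, where $\lambda$ is a rectangular left part and $\mu$ a rectangular right part of $z$, possibly empty. By induction on the size of $z$, we may assume that $\g=z\setminus\lambda$ is the last row or column, and $\b=z\setminus\mu$ the first row or column. The case $\b=\g=z$ is trivial.

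Let $e$ be the composite $\g\times\lambda\to z\to\b\times\mu$. Then $D_\mu U_\lambda(S)\subset Y$ means that $e(\g\rtimes S)\subset\b\rtimes Y$. If $\b$ and $\g$ are both rows or both columns, the first entry of $\g$ does not occur in $\b$. So no nontrivial left part of $\g$ is a right part of $\b$. Otherwise the only such part is the corner box $\b\cap\g$. Its entry does not occur in $\lambda$, so the level of $e$ is not $0$, by Lemma \ref{support}(a). In both cases Lemma \ref{support}(c) applies, with $\a=\lambda\cap\mu$.
\end{proof}

We record two consequences. Put $\Phi^m=\Phi_{p[m],p}$. First,
\begin{equation}\label{through}
q\leq z\leq p,\quad z\rtimes N\text{ irreducible},\quad S\neq0\ \Longrightarrow\ \Phi_{p,q}(S)=p\rtimes N.
\end{equation}
This also holds if $z$ has a side of length zero, since then $p\cap q$ is empty. Second, $p\cap p[m]$ is empty for large $m$, so iteration gives
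\begin{equation}\label{closed}
\Phi^m(S)\subset S\text{ for some }m\geq1\ \Longrightarrow\ S=p\rtimes D_1(S).
\end{equation}

\begin{lemma}\label{connect}
Let $p_1,\dots,p_r$ be inequivalent essentially Speh representations with irreducible product. Suppose $S\subset p_1\times\cdots\times p_r\rtimes N$ has the form $p_i\rtimes N_i$ for every $i$. Then $S=p_1\times\cdots\times p_r\rtimes N_0$ for some $N_0\subset N$.
\end{lemma}

\begin{proof}
Since $N$ is arbitrary, induction reduces us to $r=2$. Corollary \ref{swap}(b) gives $U_\a D_\a(N_1)\subset N_2$ and $U_{\a'}D_{\a'}(N_2)\subset N_1$. If $\a$ or $\a'$ is trivial, then $p_2\rtimes D_1(N_1)\subset N_1$ by Lemma \ref{compose}, and we are done. Otherwise we can place the rectangles so that $p_2\leq p_1\leq p_2[m]$ and $\Phi^m(N_1)\subset N_1$. Here $m\geq1$, as $p_1\not\simeq p_2$. Apply \eqref{closed}.
\end{proof}

The proof of the next lemma follows \cite{KKKO} and \cite[\S2]{LM}.

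\begin{lemma}\label{socle}
Suppose that $v\times v$ and $N$ are irreducible, that $\omega(-1)^{\deg v}=1$, and that $v$ and $v^\vee$ have disjoint supercuspidal supports. Then $v\rtimes N$ has a unique irreducible subrepresentation $N'$, namely the image of the leading coefficient of $J(s,v^\vee,N)$. If $N\not\simeq N\otimes\sgn$, then $N'\not\simeq N'\otimes\sgn$.
\end{lemma}

\begin{proof}
Let $N$ be arbitrary for the moment, let $K$ be the leading coefficient, and let $S\subset v\rtimes N$. Apply \eqref{J1} to $J(s,v^\vee,S)$. The leading coefficient of $J(v,v\nu^{-s})$ is a scalar, so $A(v^\vee\rtimes S)\subset v\rtimes K^{-1}(S)$. By Corollary \ref{swap}(a),
$$K(v^\vee\rtimes D_1(S))\subset S.$$
This proves the first statement. For the second, apply it to $N\oplus(N\otimes\sgn)$, on whose summands the operator has the same order. If $S$ were the graph of an isomorphism $N'\to N'\otimes\sgn$, then $D_1(S)$ would be everything. So $S$ would contain $N'\oplus(N'\otimes\sgn)$, which is absurd.
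\end{proof}

In particular, $v\rtimes N$ is irreducible if and only if $J(s,v,N)$ has invertible leading coefficient.

\section{Reducibility in corank one}
From now on $\pi$ and $\tau$ denote irreducible unitary representations of groups $G^+$.

\begin{lemma}\label{unitary}
(a) If $\s$ is basic and not self-dual, then $\s\rtimes\pi$ is irreducible.

(b) If $\s$ is irreducible, unitary and self-dual, then $J(-s,\s,\pi)J(s,\s,\pi)$ is scalar. The leading coefficient $K(\s,\pi)$ of $J(s,\s,\pi)$ is a multiple of a unitary involution.
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{socle} to $v=\s\times\s$ and use semisimplicity. In (b), the same reasoning shows that $\s\nu^s\rtimes\pi$ is irreducible for small imaginary $s\neq0$. For such $s$, both $J(-s)J(s)$ and $J(s)^*J(s)$ are scalar. Now let $s$ tend to $0$.
\end{proof}

Let $x$ and $\s$ be irreducible and unitary, with $x$ self-dual. By \eqref{J1},
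\begin{equation}\label{lead}
K(x,\s\rtimes\pi)=\mu(x,\s)\,A^{-1}(1\times K(x,\pi))A.
\end{equation}
The scalar $\mu(x,\s)\neq0$, and the difference between the two orders, are independent of $\pi$. If $\s=x$, then $A$ is scalar.

We call the self-dual basic representations {\bf sites}. They are {\bf Speh sites} or {\bf complementary sites}, and we also admit trivial sites, with $ab=0$. The four {\bf neighbors} of a nontrivial site are as follows:
\begin{align*}
u(\rho,a,b):&\quad u(\rho,a\pm1,b\pm1);\\
u(\rho,a,b;t):&\quad u(\rho,a\pm1,b;\tfrac12-t),\ u(\rho,a,b\pm1;\tfrac12-t).
\end{align*}
A site $x$ is {\bf frozen} for $\pi$ if $x\rtimes\pi$ is irreducible.

The rectangles between $p=u(\rho,a,b)\nu^e$ and $p[1]$ are obtained by increasing some of the four coordinates by one. They include all of
\begin{equation}\label{between}
u(\rho,a\pm1,b\pm1)\nu^e,\qquad u(\rho,a\pm1,b)\nu^{e\pm1/2},\qquad u(\rho,a,b\pm1)\nu^{e\pm1/2},
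\end{equation}
with independent signs.

\subsection{The first order term}
For $p$ essentially Speh, let $R(s)$ be $J(p\nu^s,p)$, multiplied by a monomial in $s$ so that $R(0)=1$. There is a linear map $\ell:p\times p\to p\otimes p$ such that, for each holomorphic family $\vp_s\in p\nu^s\times p$,
\begin{equation}\label{first}
(R(s)\vp_s)(1)=\vp_s(1)+s\,\ell(\vp_0)+O(s^2).
\end{equation}

\begin{lemma}\label{derivative}
There is an $m\geq1$, depending only on $p$, with the following property. If $S,Y\subset p\rtimes N$, and $\ell_N(f)\in p\otimes Y$ for all $f\in p\rtimes S$ with $f(1)=0$, then $\Phi^m(S)\subset Y$.
\end{lemma}

\begin{proof}
Let $g$ lie in the parabolic subgroup, with Levi part $(g_1,g_2)$. By \eqref{first},
$$\ell(g\vp)=g\cdot\Big(\ell(\vp)+\log\frac{\nu(g_2)}{\nu(g_1)}\,\vp(1)\Big).$$
So $\ell$ is equivariant on $\{\vp\mid\vp(1)=0\}$. Taking $g_1,g_2$ scalar shows that $\ell$ does not factor through $\vp(1)$. Thus $\ell$ restricts to a map of some level $i<\deg p$. Apply Lemma \ref{support}(b), noting that $\a$ has degree $i$.
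\end{proof}

\begin{lemma}\label{eigen}
Let $x$ be a Speh site. Let $N$ be unitary, and suppose $J(s,x,\cdot)$ has the same order on all components of $N$. If $E$ is an eigenspace of $K(x,N)$ and $S\subset E$ is a subrepresentation, then $\Phi^m(S)\subset S\oplus E^\perp$, where $E^\perp$ is the orthogonal complement.
\end{lemma}

\begin{proof}
Multiply $J(s,x,N)$ by a monomial to get $K(s)$, with $K(0)=1$ on $E$. By \eqref{J1}, the operator $R(s)(1\times K(s))R(s)$ maps $x\nu^s\rtimes S$ into $x\nu^{-s}\rtimes S$. Here the left factor is twisted by $\nu^{-s}$. Extend $f\in x\rtimes S$ with $f(1)=0$ to a holomorphic family with $f_s(1)=0$. Using \eqref{first} twice, we find
$$\big(R(s)(1\times K(s))R(s)f_s\big)(1)=s\,(1+K(0))\,\ell_N(f)+O(s^2).$$
Therefore $(1+K(0))\ell_N(f)\in x\otimes S$. The eigenspaces of $K(0)$ are orthogonal, so $\ell_N(f)\in x\otimes(S\oplus E^\perp)$. Apply Lemma \ref{derivative}.
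\end{proof}

\subsection{Complementary series and their ends}
Let $v=u\nu^t$, with $u$ a Speh site and $0<|t|\leq1/2$. Abbreviate $J(s,v,\pi)$ to $J_v(s)$, and write
$$J_v(s)=s^{h^-}(J_0+O(s)),\qquad J_v(s)^{-1}=s^{-h^+}(J_1+O(s)),$$
with $J_0,J_1\neq0$. The integers $h^\pm=h^\pm(v,\pi)$ satisfy $h^-\leq h^+$, with equality exactly when $J_0$ is invertible. If $\s$ is unitary, and $v\times\s$ and $v^\vee\times\s$ are irreducible, then \eqref{J1} gives
\begin{equation}\label{interval}
\min_{\pi'\subset\s\rtimes\pi}h^-(v,\pi')=h^-(v,\pi)+k,\qquad \max_{\pi'\subset\s\rtimes\pi}h^+(v,\pi')=h^+(v,\pi)+k,
\end{equation}
with $k$ depending only on $v$ and $\s$. Put
$$T(s)=(1\times J_v(s))\,R(2s)\,(1\times J_v(-s)^{-1}).$$
By \eqref{J2} and Lemma \ref{unitary}(b), this is a scalar function times $J(s,v\times v^\vee,\pi)$. By \eqref{J1}, the scalar function is the same for all components $\pi$ of a given $\s\rtimes\tau$.

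\begin{lemma}\label{T}
(a) Let $P$ be an irreducible subrepresentation or quotient of $v\times v^\vee$. The operator induced by $T(s)$ on $P\nu^s\rtimes\pi$ is holomorphic at $0$. If its value there is a scalar, this scalar is $(-1)^{h^+}$ for a subrepresentation and $(-1)^{h^-}$ for a quotient.

(b) Suppose $T(s)$ is holomorphic at $0$, and $z\rtimes\pi$ is irreducible for some $z$ with $v\leq z\leq v[1]$. Then $h^+-h^-\leq1$.
\end{lemma}

\begin{proof}
(a) By (G2) and (G3), $P$ is unitary and self-dual. So the induced operator has invertible leading coefficient. Since $T(-s)T(s)=1+O(s)$, it has order $0$. Suppose its value is the scalar $\lambda$. Compare leading coefficients in the identities
\begin{align*}
(1\times J_v(s)^{-1})\,T(s)&=R(2s)\,(1\times J_v(-s)^{-1}),\\
T(s)\,(1\times J_v(-s))&=(1\times J_v(s))\,R(2s).
\end{align*}
If $P$ is a subrepresentation, then $P\to v\otimes v^\vee$ is onto, so $1\times J_1$ is nonzero on $P\rtimes\pi$. The first identity gives $\lambda=(-1)^{h^+}$. Dually, if $P$ is a quotient, the image of $1\times J_0$ has nonzero image in $P\rtimes\pi$. The second identity gives $\lambda=(-1)^{h^-}$.

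(b) Let $d=h^+-h^-$, and let $f_s\in v\nu^s\rtimes(v^\vee\nu^s\rtimes\pi)$ be holomorphic with $f_s(1)=0$. By \eqref{first},
$$s^d\,(T(s)f_s)(1)=\pm2s\,(1\otimes J_0)\,\ell_\pi\big((1\times J_1)f_0\big)+O(s^2).$$
If $d\geq2$, the coefficient of $s$ vanishes. Lemma \ref{derivative} then gives $\Phi^m(\operatorname{Im}J_1)\subset\ker J_0$, contrary to \eqref{through}.
\end{proof}

\begin{proposition}\label{rankone}
Let $x$ be a site.
\begin{enumerate}[(a)]
\item $x$ is frozen for each component of $x\rtimes\pi$. If $x$ is frozen for $\pi$, it is frozen for each component of $\s\rtimes\pi$, for any irreducible unitary $\s$.
\item If some neighbor of $x$ is frozen for $\pi$, the eigenspaces of $K(x,\pi)$ are irreducible. In particular $x\rtimes\pi$ has length at most two.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $x$ is a Speh site. By Lemma \ref{eigen} and \eqref{closed}, $x$ is frozen if and only if $K(x,\pi)$ is scalar. So (a) follows from \eqref{lead}. In (b), \eqref{through} and \eqref{between} give $\Phi^m(S)=x\rtimes\pi$ for $S\neq0$, and Lemma \ref{eigen} gives $S=E$.

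Now let $x=v\times v^\vee$ be complementary. Being semisimple, $x\rtimes\pi$ is the direct sum of the $v\rtimes N$, over the composition factors $N$ of $v^\vee\rtimes\pi$. Each summand is irreducible by Lemma \ref{socle}. So $x$ is frozen if and only if $v^\vee\rtimes\pi$ is irreducible, that is, $h^-=h^+$. The second part of (a) follows from \eqref{interval}. Also $J(s,v,N)$ has invertible leading coefficient, and by \eqref{J1} so has $J(s,v,v\rtimes N)$. This proves the first part.

In (b), Lemma \ref{T} and \eqref{between} give $h^+-h^-\leq1$. If equality holds, the elementary divisors of $J_v(s)$ are $s^{h^-}$ and $s^{h^+}$, so $\ker J_1=\operatorname{Im}J_0$. By Lemma \ref{socle}, $v^\vee\rtimes\pi$ then has the two composition factors $\operatorname{Im}J_0$ and $\operatorname{Im}J_1$. By \eqref{interval}, the values of $h^\pm$ on the two components of $x\rtimes\pi$ differ by one. By Lemma \ref{T}(a) and \eqref{lead}, $K(x,\pi)$ has opposite eigenvalues on them.
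\end{proof}

\section{The set of components}
Fix $\tau$. For each site $x$, scale $K(x,\tau)$ to an involution $K_x$. A {\bf sheet} consists of the sites supported on a given line and its dual. Neighbors lie in the same sheet. A {\bf region} is the set of nontrivial sites of a sheet with $a+b\leq n$ (for Speh sites), or with $a,b\leq n$ (for complementary sites), for some $n$. For a finite set $J$ of nontrivial sites, let $\s_J$ be their product. Let $C_J=C_J(\tau)$ be the set of components of $\s_J\rtimes\tau$.

Suppose $I$ can be ordered so that each of its sites is frozen for $\tau$, or has a neighbor which is earlier or is frozen for $\tau$. Any finite union of regions has this property. Induce one site at a time. By Proposition \ref{rankone} and \eqref{lead}, $\s_I\rtimes\tau$ is a direct sum of irreducible representations $c$, and
\begin{equation}\label{separate}
\text{the scalars }K(x,c),\ x\in I,\text{ distinguish the summands }c.
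\end{equation}
The summands stay irreducible and inequivalent under further induction by members of $I$, or by basic representations which are not self-dual. Every irreducible unitary $\s$ is a factor of such a product. Hence we have the following.

\begin{lemma}\label{reduce}
Let $\s$ be irreducible and unitary, and let $J$ be its set of self-dual basic factors. Then $\s\rtimes\tau$ is multiplicity free, and its components are irreducibly induced from those of $\s_J\rtimes\tau$.
\end{lemma}

For $J'\subset J$, each $c\in C_J$ therefore lies in $\s_{J\setminus J'}\rtimes c_{J'}$ for a unique $c_{J'}\in C_{J'}$. The map $c\mapsto c_{J'}$ is onto, and its fiber over $\pi$ is $C_{J\setminus J'}(\pi)$. Let $\e_x(c)=\pm1$ be the eigenvalue of $K_x$ on $c_x$. By \eqref{lead}, it is a fixed multiple of $K(x,c)$.

Join distinct $c,c'\in C_J$ by an {\bf $x$--edge} if $c_{J\setminus\{x\}}=c'_{J\setminus\{x\}}$. This graph is connected. Indeed, the sum of the vertices in a connected component has the form $x\rtimes N_x$ for every $x$, and Lemma \ref{connect} applies to the Speh sites and the halves of the complementary sites. In the same way, each fiber of $C_J\to C_{J'}$ is connected by edges with labels outside $J'$.

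\begin{lemma}\label{sheets}
If no sheet meets both $J_1$ and $J_2$, then $C_{J_1\cup J_2}\to C_{J_1}\times C_{J_2}$ is bijective.
\end{lemma}

\begin{proof}
Surjectivity is Corollary \ref{swap}(a), for $\s_{J_1}$ and $\s_{J_2}$. For unions of regions, injectivity follows from \eqref{separate}. In general, suppose $c\neq c'$ lie over $(c_1,c_2)$. Enlarge $J_i$ to a union of regions $I_i$, and choose $d_i\in C_{I_i}$ over $c_i$. Apply surjectivity with $c_1$, and then $c_2$, in place of $\tau$. This lifts both $c$ and $c'$ to elements over $(d_1,d_2)$, a contradiction.
\end{proof}

Now let $I$ be a single region. By Proposition \ref{rankone}, each vertex of $C_I$ has at most one $x$--edge, and along it $\e_x$ is the only sign which changes.

\begin{lemma}\label{square}
If $x\neq y$ are not neighbors, an $x$--edge and a $y$--edge at a vertex $c\in C_I$ span a square.
\end{lemma}

\begin{proof}
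Let $\pi=c_{I\setminus\{x,y\}}$. The neighbors of $x$ and $y$ in $I$ are frozen for $\pi$, so $x\rtimes\pi$ and $y\rtimes\pi$ have length two. We must show that $x$ is not frozen for either component $\pi'$ of $y\rtimes\pi$. Let $p$ be $x$ or one of its halves, according to the type of the sheet. We claim that
$$A(p\rtimes\pi')\subset y\rtimes Y\ \Longrightarrow\ Y=p\rtimes\pi.$$
This suffices. For Speh sites, take for $Y$ the eigenspaces of $K(x,\pi)$; then $K(x,\pi')$ is not scalar, by \eqref{lead}. For complementary sites, take for $Y$ the kernels of $J_0$ and $J_1$; then $h^+-h^-$ is the same for $\pi'$ as for $\pi$, by \eqref{J1}.

Let $q$ be $y$, or its half on the line of $p$. Corollary \ref{swap}(a) removes the other half. Corollary \ref{swap}(b) then gives $U_\a D_\a(S)\subset Y$, for some nonzero $S\subset q\rtimes\pi$. We may assume $\a\neq1$, so that $q\leq p$ and $\Phi_{p,q}(S)\subset Y$. We construct $z$ with $q\leq z\leq p$ by decreasing, by one, some coordinates of $p$ which exceed those of $q$. We prefer $i_2$ to $i_1$, and $j_2$ to $j_1$, whenever there is a choice.

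For Speh sites, $p\neq q$ have the same exponent. So we can decrease one row coordinate and one column coordinate, and $z$ is a neighbor of $x$. Its value of $a+b$ exceeds that of $p$ only if $z\subset q$. Thus $z\in I$.

For complementary sites, let $e$ be the exponent of $p$. The halves of the neighbors of $x$ on this line have a common exponent $e'=e\pm1/2$, and $q$ has exponent $e$ or $e'$. Since $q\neq p$, we can decrease one coordinate so that $z$ has exponent $e'$. Then $z$ is a half of a neighbor of $x$. If a side has grown, it is still no longer than the corresponding side of $q$. So this neighbor lies in $I$.

In both cases $z\rtimes\pi$ is irreducible, and \eqref{through} proves the claim.
\end{proof}

We next show that $C_I$ is a median graph. We use two standard classes of median graphs: convex subgraphs of Cayley graphs of right-angled Coxeter groups, and Hasse diagrams of finite distributive lattices \cite{Ch,Da,Ro}.

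\subsection{Speh sites}
For $a,b\geq1$, call the four sites $u(\rho,a\pm1,b)$, $u(\rho,a,b\pm1)$ the corners of a {\bf face}. They form two opposite pairs, and corners in different pairs are neighbors. Put $v=u(\rho,a,b)\nu^{1/2}$. By (G3), the products $P^+$ and $P^-$ of the two pairs are a subrepresentation of $v\times v^\vee$ and the corresponding quotient.

\begin{lemma}\label{face}
If one corner is frozen for $\pi$ and another is not, then $h^+(v,\pi)-h^-(v,\pi)\leq1$.
\end{lemma}

\begin{proof}
By \eqref{between} and Lemma \ref{T}(b), it is enough to show that $T(s)$ is holomorphic at $0$. Suppose it is not. By Lemma \ref{T}(a), its leading coefficient gives a nonzero map $P^-\rtimes\pi\to P^+\rtimes\pi$. So these representations have a common component $\Pi$, and all four corners are frozen for $\Pi$.

Let $J$ be the set of nontrivial corners. Viewed in $P^\pm\rtimes\pi$, the component $\Pi$ has a unique lift $c^\pm\in C_J(\pi)$. For $x\in J$, both $x\times v$ and $x\times v^\vee$ are irreducible. Hence \eqref{lead} also holds for $\s=v\times v^\vee$, and $\mu(x,P^+)=\mu(x,P^-)$. Computing $K(x,\Pi)$ in the two ways gives $\e_x(c^+)=\e_x(c^-)$. Since one corner is frozen for $\pi$, \eqref{separate} gives $c^+=c^-$. By the uniqueness of the two lifts, this vertex has no edges. As $C_J(\pi)$ is connected, it is a single point. Then all the corners are frozen for $\pi$, a contradiction.
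\end{proof}

\begin{proposition}\label{speh}
If $I$ consists of Speh sites, then $C_I$ is a median graph, and no square is labelled by a pair of neighbors.
\end{proposition}

\begin{proof}
Let $W$ be the right-angled Coxeter group with generators $I$, in which two generators commute exactly when they are not neighbors. A path in $C_I$ spells a word. By Tits' theorem \cite{Da}, a word can be changed into any reduced word for the same element by commutations and cancellations. By Lemma \ref{square}, these moves can be made on paths.

We claim that in a path spelling a reduced word, every neighbor of $x$ which is trivial or lies in $I$ occurs between any two occurrences of $x$. For a trivial neighbor, this says that $x$ occurs at most once.

Let $xwx$ be a shortest counterexample. Then $x$ does not occur in $w$, so by minimality no neighbor of $x$ occurs twice in $w$. Some neighbor does occur, as the word is reduced. Of the four neighbors, only the one with largest $a+b$ can be nontrivial and outside $I$. Going around $x$, we find a face, with corners trivial or in $I$, containing $x$, a neighbor $y$ which occurs once in $w$, and a neighbor $y'$ which does not occur.

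All vertices of the path lie over one $\pi\in C_{y'}$. For this $\pi$ the site $y'$ is frozen and $x$ is not. By Lemma \ref{face} and \eqref{interval}, there is a $k$ with
$$k\leq h^-(v,c)\leq h^+(v,c)\leq k+1$$
at every vertex $c$ of the path. By \eqref{J2} and Lemma \ref{T}(a), $(-1)^{h^\pm(v,c)}$ is, up to a sign independent of $c$, the product of the signs $\e(c)$ at the two factors of $P^\pm$.

Suppose $x$ is a factor of $P^+$, so that $P^-=y\times y'$. Then $h^-$ is constant on each of the two $x$--edges, with different values. On one of them $h^-=k+1$, and so $h^+=k+1$ at both ends. But $h^+$ changes parity along an $x$--edge. If $x$ is a factor of $P^-$, we argue in the same way with the edge on which $h^+=k$. This proves the claim.

Fix $c_0\in C_I$, and let $\Omega\subset W$ be the set of elements spelled by paths from $c_0$. By the first paragraph $\Omega$ is convex, and the endpoint map $\Omega\to C_I$ is well defined. It is onto by connectedness. By the claim, $u(\rho,a,b)$ occurs at most $\min(a,b)$ times in a reduced word spelled by a path, so $\Omega$ is finite. The closed paths at $c_0$ therefore give a finite subgroup of $W$. A nontrivial element of finite order is conjugate to a product of distinct commuting generators \cite{Da}, so some letter $x$ occurs in it an odd number of times. For a closed path this is impossible, since $\e_x$ returns to its value. Thus $\Omega\to C_I$ is an isomorphism of labelled graphs, and both statements follow.
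\end{proof}

\subsection{Complementary sites}
\begin{proposition}\label{comp}
If $I$ consists of complementary sites, then $C_I$ is a median graph. If $I$ contains all nontrivial neighbors of $x$, no square is labelled by $x$ and a neighbor of $x$.
\end{proposition}

\begin{proof}
Choose one of the two lines of the sheet, and let $v_x$ be the half of $x$ on it. Put $h_x(c)=h^\pm(v_x,c)$. By \eqref{interval} and the proof of Proposition \ref{rankone}, an $x$--edge changes $h_x$ by $\pm1$ and fixes the other $h_y$. By \eqref{separate}, $h:C_I\to\Z^I$ is injective.

We claim that two upward edges at a vertex $c$ span a square, and likewise two downward edges. Let $x,y$ be their labels, and let $\pi=c_{I\setminus\{x,y\}}$. Each of $x,y$ has a neighbor frozen for $\pi$, so $h_x$ and $h_y$ each take two values over $\pi$. Let $N$ be the irreducible subrepresentation of $v_x^\vee\rtimes\pi$, and let $q=v_x$ or $v_y$. By Corollary \ref{swap}(a), the leading coefficient of $1\times J(s,q,\pi)$ is nonzero on $A(q\rtimes N)$. So the component $v_x\rtimes N$ of $x\rtimes\pi$ attains the minimum in \eqref{interval} for both choices of $q$. Therefore some vertex over $\pi$ minimizes both $h_x$ and $h_y$. Using the other line, some vertex maximizes both. This proves the claim.

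Take a shortest path from $c$ to $c'$. By the claim we may interchange consecutive steps in opposite directions, and so shuffle the upward and downward steps at will. No label occurs in both directions, since two such steps could be brought together and cancelled. Putting all upward steps first, or last, gives paths through $\max(h(c),h(c'))$ and $\min(h(c),h(c'))$. So $h(C_I)$ is a sublattice of $\Z^I$, and $C_I$ is its Hasse diagram.

Finally, suppose a square has labels $x$ and a neighbor $y$, and let $\pi$ be its image in $C_{I\setminus\{x,y\}}$. Let $p$ be the half of $x$ with positive exponent, and put $p'=p\nu^{-1}$. By (G3), $p'\times p$ has composition factors $q_1\times q_2$ and $q_3\times q_4$, where the $q_i$ are halves of the four neighbors of $x$. Say $q_1$ is a half of $y$. The other three neighbors are frozen for $\pi$, so $p'\times p\rtimes\pi$ has length at most three. Hence $p'\rtimes N$ is irreducible for one of the two composition factors $N$ of $p\rtimes\pi$. So is $p^\vee\rtimes N$, which is a component of $x\rtimes\pi$.

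By \eqref{J2}, $J(s,p'\times p,N)$ has invertible leading coefficient, and hence so has $J(s,q_1\times q_2,N)$. By Lemma \ref{socle}, $q_1\times q_2\rtimes N$, and so $q_1\rtimes N$, is irreducible. By \eqref{J1}, $y$ is then frozen for $p^\vee\rtimes N$. This contradicts the existence of the square.
\end{proof}

\subsection{The polytope}
We recall the basic facts on finite median graphs \cite{Ch,Ro}. The edges fall into {\bf walls}, the classes generated by being opposite in a square. Deleting a wall leaves two sides, and a shortest path crosses only the walls separating its ends. A choice of one side of each wall comes from a vertex if and only if the chosen sides meet pairwise. Two walls {\bf cross} if each side of one meets each side of the other; this happens exactly when they pass through a common square. Two walls which do not cross, and are not separated by a third, contain edges with a common end.

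\begin{theorem}\label{main}
Let $\tau$ be an irreducible unitary representation of $GPin(V_0)$. For each site $x$, with parameters $a,b$, the components of $x\rtimes\tau$ can be numbered $\pi_{x,0},\dots,\pi_{x,n_x}$ so that the following hold. We identify $C_x$ with $\{0,\dots,n_x\}$.
\begin{enumerate}[(i)]
\item $n_x\leq\min(a,b)$, and the eigenvalues of $K_x$ on the $\pi_{x,j}$ alternate.
\item For every finite $J$, the map $C_J\to\prod_{x\in J}C_x$ is injective.
\item If $x,y$ are neighbors, there are $\eta=\pm1$ and $d\in\Z$ with
$$C_{\{x,y\}}=\{(j_x,j_y)\in C_x\times C_y\mid d\leq j_x+\eta j_y\leq d+1\}.$$
If $I$ is a finite union of regions, $C_I$ is defined by these conditions alone.
\item For every finite $J$, $C_J$ is the set of integer points of the polytope
$$\mathcal P_J(\tau):\qquad 0\leq j_x\leq n_x,\qquad \pm j_x\pm j_y\leq d^{\pm\pm}_{xy}\qquad(x,y\in J,\ x\neq y),$$
where $d^{\pm\pm}_{xy}$ is the maximum of $\pm j_x\pm j_y$ on $C_{\{x,y\}}$.
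\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{sheets} we may work in one sheet. Let $I\supset J$ be a region. By \eqref{separate}, opposite edges of a square have the same label, so each wall has a label. Walls with the same label do not cross. The fibers of $C_I\to C_J$ are the connected components left after deleting the edges with labels in $J$. So an element of $C_J$ is determined by its position relative to the $J$--walls. This proves (ii).

It also shows that, if no two $J$--walls cross, then $C_J$ is the vertex set of a tree whose edges are these walls. If two of them cross, $|C_J|$ exceeds the number of $J$--walls by more than one. Thus $C_x$ is a tree, and no $x$--wall crosses a $y$--wall if and only if $|C_{\{x,y\}}|=|C_x|+|C_y|-1$. This condition does not involve $I$. It holds for neighbors, by Propositions \ref{speh} and \ref{comp} applied to a large region.

Let $x,y$ be neighbors. By Proposition \ref{rankone}(b), a vertex of the tree $C_{\{x,y\}}$ has at most one edge with each label. So this tree is a path with alternating labels. Hence $C_x$ and $C_y$ are paths, and we number them in order. Enlarging $I$ can only remove edges from the tree $C_x$, so the order is independent of $I$, up to reversal. We obtain the formula in (iii), and $n_x\leq n_y+1$. If $x$ has a trivial neighbor, then $n_x\leq1$. This gives (i).

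Now suppose $(j_x)_{x\in I}$ satisfies the conditions in (iii). It selects a side of each wall. If it is not in $C_I$, two selected sides are disjoint. Choose them so that the fewest walls separate their walls. The selected side of a separating wall would be disjoint from one of the two, so there is no separating wall. The two walls then contain edges with a common end which span no square. By Lemma \ref{square} their labels $x,y$ are neighbors. This contradicts $(j_x,j_y)\in C_{\{x,y\}}$, and proves (iii).

For (iv), eliminate the variables in $I\setminus J$ one at a time. Each is subject to lower and upper bounds of the form $d$ or $\pm j_y+d$, with $d\in\Z$. An integer value exists exactly when each lower bound is at most each upper bound. The resulting inequalities are again of this form, after rounding those of the form $\pm2j_y\leq d$. So $C_J$ is defined by such inequalities. Each of them holds on the corresponding $C_x$ or $C_{\{x,y\}}$, and therefore on $\mathcal P_J(\tau)$. Since $C_J\subset\mathcal P_J(\tau)$, we have (iv).
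\end{proof}

\section{Commuting algebras for $GSpin$ groups}
To pass to the connected group we need one more lemma.

\begin{lemma}\label{sign}
If $\tau\not\simeq\tau\otimes\sgn$, then $\s\rtimes(\tau\oplus(\tau\otimes\sgn))$ is multiplicity free for every irreducible unitary $\s$.
\end{lemma}

\begin{proof}
Suppose first that no factor of $\s$ is a Speh site. Enlarge $\s$ so that its self-dual factors fill a union $I$ of regions, and its other factors occur in pairs. Induce in the order used for \eqref{separate}. By the proofs of Lemma \ref{unitary}(a) and Proposition \ref{rankone}, each component of $\s\rtimes\tau$ arises from $\tau$ by repeating the step $N\mapsto N'$ of Lemma \ref{socle}. So no component is fixed by $\sgn$. Twisting by $\sgn$ multiplies $K(x,c)$ by $\sgn(w)=(-1)^{\deg x}$, which is $1$ for $x\in I$. By \eqref{separate}, it cannot take one component to another.

It remains to show that $x\rtimes N$ is multiplicity free if $x$ is a Speh site and $N$ is unitary and multiplicity free. We use induction on $\deg x$. Write $\Phi^m=U_\a D_\a$. Here $\a$ is a smaller Speh site, so $\a\rtimes N$ is multiplicity free. Suppose $\phi:S_1\to S_2$ is a unitary isomorphism between orthogonal irreducible subrepresentations of $x\rtimes N$. Compare the orders and leading coefficients of $J(s,x,S_i)$, using \eqref{lead}. We see that, after replacing $N$ by a summand, both $S_i$ lie in one eigenspace $E$ as in Lemma \ref{eigen}.

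By that lemma and \eqref{dual}, $D_\a$ takes orthogonal subrepresentations of $E$ to orthogonal ones. Let $S^\pm$ be the graph of $\pm\phi$. The orthogonal projection onto $D_\a(S_1)$ kills $D_\a(S_2)$, and it preserves every subrepresentation of $\a\rtimes N$. Hence $D_\a(S_1)\subset D_\a(S^+)\cap D_\a(S^-)$. But $S^+\perp S^-$, a contradiction.
\end{proof}

We return to the notation of the introduction. Thus $\s=\s_1\otimes\cdots\otimes\s_r\otimes\tau$ is any irreducible unitary representation of a Levi subgroup $M$ of $G=GSpin(V)$. Let $J$ be the set of self-dual basic factors of $\s_1\times\cdots\times\s_r$.

\begin{theorem}\label{odd}
Suppose $V_0\neq0$ and $\tau$ extends to a representation $\tau^+$ of $GPin(V_0)$. This always holds if $\dim V$ is odd. Then
$$i_{G,M}(\s)=\bigoplus_{j\in\mathcal P_J(\tau^+)\cap\Z^J}\pi_j,$$
with the $\pi_j$ irreducible and inequivalent. Let $e_{x,k}\in\mathcal C(\s)$ be induced by the projection of $x\rtimes\tau^+$ onto $\pi_{x,k}$. Then $\mathcal C(\s)$ is the commutative algebra with generators $e_{x,k}$ and relations
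$$\sum_ke_{x,k}=1,\qquad e_{x,k}e_{x,l}=0\ \ (k\neq l),\qquad e_{x,k}e_{y,l}=0\ \ \big((k,l)\notin C_{\{x,y\}}\big).$$
\end{theorem}

\begin{proof}
In odd dimension $GPin(V_0)$ has an odd central element, so $\tau$ extends. The representation $i_{G,M}(\s)$ is the restriction of $\s_1\times\cdots\times\s_r\rtimes\tau^+$. By Lemma \ref{sign}, the components of the latter stay irreducible and inequivalent on $G$. Apply Lemma \ref{reduce} and Theorem \ref{main}. The presentation follows, since by Theorem \ref{main}(iv) a tuple lies in $C_J$ exactly when each of its pairs lies in $C_{\{x,y\}}$.
\end{proof}

\begin{theorem}\label{even}
In the remaining cases, let $\tau^+$ be the irreducible representation of $GPin(V_0)$ induced from $\tau$. Twisting by $\sgn$ defines an involution of $\mathcal P_J(\tau^+)\cap\Z^J$, acting on each coordinate by $j_x\mapsto j_x$ or $j_x\mapsto n_x-j_x$. The representation $i_{G,M}(\s)$ is multiplicity free, and its components correspond to the orbits of this involution. The algebra $\mathcal C(\s)$ is the fixed subalgebra of the algebra presented in Theorem \ref{odd}.
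\end{theorem}

\begin{proof}
We have $\Ind_G^{G^+}i_{G,M}(\s)=\s_1\times\cdots\times\s_r\rtimes\tau^+$, which is multiplicity free. Each component of $i_{G,M}(\s)$ induces to the sum over one $\sgn$--orbit. Twisting by $\sgn$ commutes with all the maps $C_J\to C_{J'}$, so it acts by an automorphism on each path $C_x$.
\end{proof}

\begin{corollary}\label{Rgroup}
Suppose the $\s_i$ are discrete series, and $\tau$ is any irreducible unitary representation. Let $\Omega$ be the set of classes $x$ among the $\s_i$ for which $x\rtimes\tau^+$ is reducible. Then $\mathcal C(\s)\simeq\C[R]$, where $R=\Z_2^\Omega$ in the case of Theorem \ref{odd}. In the case of Theorem \ref{even}, $R\subset\Z_2^\Omega$ is the group of subsets of even total degree.
\end{corollary}

\begin{proof}
Here $b=1$, so $n_x\leq1$. For inequivalent unitary discrete series $x$ and $y$, no nontrivial left part of $x$ is a right part of $y$. By Corollary \ref{swap}(a), $C_{\{x,y\}}=C_x\times C_y$. So the polytope is the cube $[0,1]^\Omega$. The products of distinct $K_x$, $x\in\Omega$, form a basis for the functions on its vertices. Twisting by $\sgn$ multiplies $K_x$ by $(-1)^{\deg x}$.
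\end{proof}

For split $G$ and $\tau$ in the discrete series, these are the $R$--groups of \cite{BG}.

\begin{remark}\label{example}
\rm Taking $\omega=1$ gives all the above results for $SO(V)$ and $O(V)$. Let $x$ and $y$ be the Steinberg and trivial representations of $GL_2(F)$. Both $x\rtimes1$ and $y\rtimes1$ are reducible representations of the split group $SO_5(F)=PGSp_4(F)$ \cite{ST}. The sites $x=u(1,2,1)$ and $y=u(1,1,2)$ are neighbors. By Theorem \ref{main}(iii), the polytope for $x\times y\rtimes1$ is a triangle, and this representation of $SO_9(F)$ has exactly three components. So the hypothesis on the $\s_i$ in Corollary \ref{Rgroup} cannot be dropped, and the relations from corank two in Theorem \ref{odd} are needed.
\end{remark}

\end{document}
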